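\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\tp}{{\mathrm{T}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Vector-valued Allen--Cahn through singularities]{Global Sharp Interface Limit for the Keller--Rubinstein--Sternberg Problem through Generic Singularities}
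\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the system
\[
\partial_tu=\Delta u-\ve^{-2}\partial_uF(u),\qquad u:\Omega\subset\R^m\to\R^N,
\]
where $F\ge0$ is any smooth confining potential that vanishes on two disjoint compact sets. This includes the matrix-valued Allen--Cahn equation with wells $O^\pm(n)$. For well-prepared data we prove that, for all times, the transition layer follows the mean curvature flow and the energy converges with multiplicity one, provided that the singularities of the flow are spherical or nondegenerate cylindrical. By a theorem of Daniels-Holgate, Hershkovits and Sz\'ekelyhidi, this covers a generic closed initial surface in $\R^3$ and a generic mean convex initial hypersurface in every dimension. Nothing is assumed about the symmetry of $F$ or about its connecting orbits.

The proof has two ingredients. The first is a sharp expansion of the arrival time, which shows that the flow leaves a singularity as an approximate self-expander with bowl solitons at its tips. The second is a weighted relative energy that is monotone near these tips, although the square of the curvature is not integrable in time. The critical perturbation is a vortex filament attached to a tip. It is controlled by a conformal vector field of the bowl and a Hardy-type null Lagrangian.
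\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and related results}

Phase field models replace a moving phase boundary by a layer of width $\ve$. The basic example is the Allen--Cahn equation
\begin{equation}\label{AC}
\partial_tu^\ve=\Delta u^\ve-\ve^{-2}\partial_uF(u^\ve),\qquad u^\ve:\Omega\times[0,\infty)\to\R^N .
\end{equation}
For $N=1$ and a double well $F$, the limit $\ve\to0$ is understood for all times. The layer moves by mean curvature, also after singularities have formed, in the viscosity sense \cite{ESS} and in the sense of Brakke \cite{Ilm}. Both proofs use the maximum principle, and the extension to systems is one of the questions raised in \cite{Ilm}.

Rubinstein, Sternberg and Keller \cite{RSK1,RSK2} considered potentials that vanish on two disjoint submanifolds of $\R^N$. Their expansions predict that the interface moves by mean curvature and that the bulk phases follow the harmonic map heat flow. Minimizers were analyzed by Lin--Pan--Wang \cite{LPW}. For the matrix potential
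\begin{equation}\label{matrix}
F(\mathbf A)=\tfrac14\|\mathbf A^\tp\mathbf A-\mathbf I\|^2,\qquad \mathbf A\in\R^{n\times n},
\end{equation}
Fei--Lin--Wang--Zhang \cite{FLWZ} found the boundary conditions that couple the two phases, and they justified the limit as long as the limit system has a smooth solution. Radial potentials are treated by expansions in \cite{DW}. The relative energy method of Fischer--Laux--Simon \cite{FLS} was applied to liquid crystals by Laux--Liu \cite{LL}, to potentials depending on the distance to the wells by Liu \cite{Liu}, and to \eqref{matrix} by Wang \cite{Wang}. All these dynamical results end before the first singular time of the interface. The same is true of the multiphase result \cite{FM}.

Much less is known past singularities. The theorem of Laux--Simon \cite{LS} for finitely many wells assumes that the energies converge. Planar systems are studied in \cite{DFWW}. Laux--Takasao \cite{LT} recently obtained an unconditional global result for a specially designed, $\ve$-dependent potential, whose components are weakly coupled and whose wells are points. They point out that global convergence is open for potentials such as \eqref{matrix}, even when the zero set has only two components.

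In this paper we prove global convergence of the interface and of the energy for all two-well potentials and generic initial surfaces.

\subsection{Presentation of the problem and main results}

Let $m\ge2$ and let $\Omega\subset\R^m$ be a cube with periodic boundary conditions. We assume:
\begin{itemize}
\item[(F)] $F\in C^\infty(\R^N)$ is nonnegative, $\{F=0\}$ is the union of two disjoint nonempty compact sets $\Sigma_\pm$, and $u\cdot\partial_uF(u)\ge0$ for large $|u|$.
\end{itemize}
Smooth data then give global smooth solutions of \eqref{AC}. Let $d_F$ be the distance defined by the length element $\sqrt{2F}\,|du|$. The surface tension and the energy density are
\[
\sigma=d_F(\Sigma_-,\Sigma_+)>0,\qquad e_\ve=\frac\ve2|\nabla u^\ve|^2+\frac1\ve F(u^\ve).
\]

Let $\Gamma_0=\partial\Omega_0^+$ be a smooth closed hypersurface in the interior of $\Omega$. Let $\Gamma_t$ be a mean curvature flow starting from it, understood as a unit-regular cyclic Brakke flow as in \cite{SWX}. A singularity is called spherical or cylindrical if its tangent flow is a round sphere or a round cylinder of multiplicity one. The following notion is due to Angenent--Vel\'azquez \cite{AV} and Sun--Xue \cite{SX}.

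\begin{Definition}\label{def:nondeg}
Let $(0,0)$ be a cylindrical singularity modeled on $\mathcal C=S^j(\sqrt{2j})\times\R^k$, where $j,k\ge1$ and $j+k=m-1$. It is \emph{nondegenerate} if, as $\tau\to\infty$, the hypersurface $e^{\tau/2}\Gamma_{-e^{-\tau}}$ is, over each compact part of $\mathcal C$, the graph of
\[
\frac{\sqrt{2j}}{4\tau}\big(|y|^2-2k\big)+o(\tau^{-1}),\qquad y\in\R^k .
\]
\end{Definition}

Our assumption on the interface is:
\begin{itemize}
\item[(G)] every singularity of $\Gamma_t$ is spherical or nondegenerate cylindrical.
\end{itemize}
By \cite[Corollary 1.3]{SWX}, the flow is then unique, and it is smooth away from finitely many space-time points. It divides $\Omega$ into phases $\Omega_t^\pm$, which vary continuously in $L^1$.

We call smooth initial data \emph{well prepared} if, as $\ve\to0$,
\begin{equation}\label{prepared}
\dist(u^\ve(\cdot,0),\Sigma_\pm)\to0\ \text{ in measure on }\Omega_0^\pm,\qquad \int_\Omega e_\ve(x,0)\,dx\to\sigma\CH^{m-1}(\Gamma_0).
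\end{equation}
No rate is required. Our main result is the following.

\begin{Theorem}\label{thm:main}
Assume {\rm(F)}, {\rm(G)} and \eqref{prepared}. Then for every $t\ge0$, as $\ve\to0$:
\begin{itemize}
\item[(i)] $\dist(u^\ve(\cdot,t),\Sigma_\pm)\to0$ in measure on $\Omega_t^\pm$;
\item[(ii)] $e_\ve(\cdot,t)\,dx\rightharpoonup\sigma\,\CH^{m-1}\llcorner\Gamma_t$ as measures;
\item[(iii)] $\frac\ve2|\nabla u^\ve(\cdot,t)|^2-\frac1\ve F(u^\ve(\cdot,t))\to0$ in $L^1(\Omega)$.
\end{itemize}
\end{Theorem}

Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} proved that if the flow of a closed hypersurface has only spherical and cylindrical singularities, then an arbitrarily small perturbation of the initial hypersurface achieves (G). Their hypothesis holds for mean convex flows \cite{White}, and for generic surfaces in $\R^3$ \cite{CCMS,CCS,BK}. We therefore obtain:

\begin{Corollary}\label{cor:generic}
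Let $\Gamma_0$ be a generic closed surface in $\R^3$, or a generic closed mean convex hypersurface in $\R^m$, in the sense of \cite{DHS}. Then {\rm(i)--(iii)} hold for all $t\ge0$, for every potential satisfying {\rm(F)} and all well-prepared data. In particular they hold for \eqref{matrix}, with $\Sigma_\pm=O^\pm(n)$, for every $n$.
\end{Corollary}

As far as we know, these statements are new for general $F$ even when $\Sigma_\pm$ are two points of $\R^2$.

Theorem \ref{thm:main} concerns the interface and the energy. It makes no claim about the harmonic map flow in the bulk. In fact, the description of the bulk by maps of finite Dirichlet energy, as in \cite{FLWZ}, cannot in general be continued for all times.

\begin{Proposition}\label{prop:defect}
Let $m=3$ and let $F$ be given by \eqref{matrix} with $n=2$. There are a torus $\Gamma_0$ satisfying {\rm(G)}, well-prepared data with energy $\sigma\CH^2(\Gamma_0)+O(\ve)$, and a compact set $\mathcal K\subset\{(x,t):t\ge0,\ x\in\Omega_t^-\}$ such that $\int_{\mathcal K}|\nabla_{x,t}\mathbf A^\ve|^2\to\infty$.
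\end{Proposition}

\begin{Remark}
We do not treat degenerate or conical singularities, and our argument gives no rate in $\ve$.
\end{Remark}

\subsection{Main difficulties and key ideas}

System \eqref{AC} has no comparison principle, and in general it has no monotonicity formula with the scaling of a hypersurface. We use a relative energy, following \cite{FHLS,FLS,HL}. The standard estimate lets it grow at a rate given by the square of the curvature. At time $t>0$ after a nondegenerate singularity, this rate is $|\log t|/t$. Gronwall's inequality then loses more than any power of $t$, so it cannot exclude that extra energy is created at the singular point.

\subsubsection{The flow is almost an expander}
Let $U$ be the arrival time near the singular point. We prove that
\[
x\cdot\nabla U-2U=O\big(|x|^2/\log^2|x|\big),
\]
and we compute the leading term. The tips of $\Gamma_t$ lie at distance $\sqrt{2t|\log t|}$ from the singular point. There the flow solves the expander equation up to a relative error $1/|\log t|$. We therefore weight the relative energy by $e^{|x|^2/4t}$, as in the relative entropy of expanders \cite{DS,BW}, and we calibrate it by the level sets of $U$. This lowers the growth rate to $C/t$.

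\subsubsection{The critical exponent}
The value of $C$ now matters. Normalize the weight to be one at the tips. Up to logarithms, the energy available near the singular point is $t^{(m-1)/2}$, so we need a growth exponent strictly below $(m-1)/2$.

One cannot hope to damp all perturbations. For $m=3$ the limit energy may contain a vortex filament that trails behind a tip, and its weighted energy grows like $t^{1/2}$. We show that no perturbation grows much faster than this one. Three terms are added to the dilation field. A conformal vector field of the bowl damps the energy away from the axis. A normal compression damps the tilting of the interface at the tip. A null Lagrangian damps the parts of the interface that are displaced from the tip.

The resulting inner estimate is glued to two simpler outer estimates. The three weights are different powers of $t$ on the overlaps, which makes the gluing errors integrable in time.

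\subsection{Notations}
\begin{itemize}
\item For matrices, $A:B=A_{il}B_{il}$ and $|A|^2=A:A$.
\item For a unit vector $\nu$, we write $\Pi=I-\nu\otimes\nu$ and $E_{\nu\nu}=\nu\cdot E\nu$.
\item Constants $c,C>0$ may depend on the flow $\Gamma_t$. We write $a\asymp b$ if $ca\le b\le Ca$.
\item $\bar\gamma\in C_c^\infty((-1,1))$ is even, nonincreasing on $[0,1)$, and equal to $1-\ell^2$ near $\ell=0$. Thus $1-\bar\gamma\asymp\min\{\ell^2,1\}$ and $|\bar\gamma'|^2+|\ell\bar\gamma'|\le C(1-\bar\gamma)$.
\end{itemize}

\section{Limit measures and the weighted relative energy}

\subsection{Compactness}

Let $\psi^\ve=\min\{d_F(u^\ve,\Sigma_-),\sigma\}$. Wherever this Lipschitz function is differentiable, $|\partial_h\psi^\ve|\le\sqrt{2F(u^\ve)}\,|\partial_hu^\ve|$ for every space-time direction $h$. Regard $\R^N$ as a subspace of $\R^{N+1}$, and put $G=\sqrt\ve\,\nabla u^\ve$ and $G_0=\sqrt\ve\,\partial_tu^\ve$. By linear algebra there is a measurable vector $p\in\R^{N+1}$ such that, almost everywhere,
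\[
\nabla\psi^\ve=G^\tp p,\qquad \partial_t\psi^\ve=G_0\cdot p,\qquad |p|^2=2F(u^\ve)/\ve .
\]
Then $e_\ve=\frac12|G|^2+\frac12|p|^2$, and \eqref{AC} gives
\begin{equation}\label{laws}
\partial_te_\ve=\dv(G^\tp G_0)-|G_0|^2,\qquad \dv(e_\ve I-G^\tp G)=-G^\tp G_0 .
\end{equation}

In particular $\int e_\ve\,dx$ is nonincreasing and $\iint|G_0|^2\le C$. Hence $\psi^\ve$ is bounded in $L^\infty_tBV_x\cap C_t^{1/2}L^1_x$, and $t\mapsto\int we_\ve\,dx$ is bounded in $BV_{loc}$ for each smooth $w(x)$. Along a subsequence we have, for every $t\ge0$,
\[
e_\ve(\cdot,t)\,dx\rightharpoonup\mu_t,\qquad \psi^\ve(\cdot,t)\to\psi(t)\ \text{ in }L^1,\qquad |\nabla\psi(t)|\le\mu_t .
\]
The map $t\mapsto\psi(t)$ is continuous in $L^1$. It takes only the values $0$ and $\sigma$, because $\int F(u^\ve)\,dx\le C\ve$. Write
\[
\nabla\psi(t)=J\mu_t,\qquad \mu=\mu_t\,dt .
\]

The Gram matrices of the columns of $(G,p)$ converge, along a further subsequence, to a nonnegative matrix-valued measure with trace $2\mu$. We denote the columns of the square root of its density again by $(G,p)$. Then
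\begin{equation}\label{gram}
|G|^2+|p|^2=2,\qquad J=G^\tp p\qquad \mu\text{-a.e.}
\end{equation}

The next lemma says that the limit stress is tangent to the phase boundary. The blow-up argument is familiar from the theory of generalized varifolds \cite{AS}.

\begin{Lemma}\label{lem:tangent}
We have $G^\tp GJ=J$ $\mu$-almost everywhere.
\end{Lemma}

\begin{proof}
The set $\{\psi=\sigma\}$ has locally finite perimeter in space-time. Let $M$ be its reduced boundary, with inner normal $\mathsf n=(\mathsf n_x,\mathsf n_t)$. Then $J\mu=\sigma\mathsf n_x\CH^m\llcorner M$.

By \eqref{laws}, the spatial divergence of $\mathsf T=(I-G^\tp G)\mu$ is a locally finite measure. At $\CH^m$-almost every point of $M$, this measure has finite upper $m$-density, and the $m$-dimensional blow-ups of $\mathsf T$ converge to $\mathsf T_0\CH^m\llcorner\mathsf n^\perp$. Here $\mathsf T_0$ is the density of $\mathsf T$ with respect to $\CH^m\llcorner M$. The divergence of the blow-up at scale $r$ has local mass $O(r)$. So the limit is divergence free, which means $\mathsf T_0\mathsf n_x=0$. This proves the lemma, since on $\{J\ne0\}$ the measure $\mu$ is absolutely continuous with respect to $\CH^m\llcorner M$.
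\end{proof}

\subsection{The relative energy density}

Let $\xi=\gamma\nu$ with $0\le\gamma\le1$ and $|\nu|=1$. Define
\begin{equation}\label{defs}
\begin{gathered}
\fe=1-\xi\cdot J,\qquad P=G-p\otimes\xi,\qquad \zeta=1-\gamma^2,\\
\CN=|P\nu|^2+\zeta|p|^2,\qquad T=1-|G\nu|^2 .
\end{gathered}
\end{equation}
From \eqref{gram} we get $\zeta\le2\fe$ and
\begin{equation}\label{algebra}
2\fe=|P\Pi|^2+\CN,\qquad J=P^\tp p+\gamma|p|^2\nu,\qquad T=\fe-|P\nu|^2-\gamma\,p\cdot P\nu .
\end{equation}

\begin{Lemma}\label{lem:T}
We have $-4\fe\le T\le2\fe$ $\mu$-almost everywhere. Moreover $T\le\fe$ where $\gamma=0$.
\end{Lemma}

\begin{proof}
If $\gamma=0$ or $J=0$, then $T\le1=\fe$. If $J\ne0$, let $\bar\nu=J/|J|$. Lemma \ref{lem:tangent} gives $G^\tp G\ge\bar\nu\otimes\bar\nu$, so
\[
T\le1-(\nu\cdot\bar\nu)^2\le2(1-|\nu\cdot\bar\nu|)\le2\fe .
\]

For the lower bound it suffices to show that $p\cdot P\nu=J\cdot\nu-\gamma|p|^2$ is at most $3\fe$. This is clear if $\fe\ge1$. If $\fe<1$, then $J\ne0$ and $|G\bar\nu|=1$. Hence $|J|\le|p|\le1$. The numbers $\gamma$, $|p|$ and $J\cdot\nu$ then all lie in $[1-\fe,1]$, and the claim follows.
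\end{proof}

For a vector field $B$ with symmetric gradient $E$, put
\begin{equation}\label{defD}
\CD[B]=(\Pi:E)\,\fe-(P^\tp P):(E-E_{\nu\nu}\,\nu\otimes\nu)+E_{\nu\nu}T .
\end{equation}
This expression is linear in $B$, and $|\CD[B]|\le C|\nabla B|\,\fe$ by Lemma \ref{lem:T}. Where $\gamma=0$ it does not depend on the choice of $\nu$.

\subsection{The weighted inequality}

Let $w\ge0$ be a weight with $\sqrt w$ smooth. Let $\gamma$ and $B$ be smooth near $\supp w$, and let a dot denote $\partial_t+B\cdot\nabla$. We call $(\xi,B)$ \emph{admissible} if, near $\supp\gamma$, we have $\nu=\nabla s/|\nabla s|$ for a smooth function $s$ with $\nabla s\neq0$ such that $\dot s$ depends only on $(s,t)$. We set
\[
\CE[w,\xi](t)=\int_\Omega w\,\fe\,d\mu_t .
\]

\begin{Proposition}\label{prop:weighted}
Let $(\xi,B)$ be admissible. Put $\Phi=\log w$, $Z=B-\nabla\Phi$ and $\varrho=B\cdot\xi+\dv\xi$. Then
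\[
\CE[w,\xi]\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega wQ\,d\mu_t\,dt,
\]
where
\begin{equation}\label{defQ}
Q=\dot\Phi\,\fe+\CD[B]-\dot\gamma\,J\cdot\nu+\tfrac14|PZ+\varrho\,p|^2 .
\end{equation}
\end{Proposition}

\begin{proof}
We compute for fixed $\ve$. Let $a=\dot\Phi+\dv B$ and $G_*=G_0+GB$. Test the first identity in \eqref{laws} with $w$ and the second with $wB$. This gives
\[
\frac d{dt}\int we_\ve=\int w\Big(ae_\ve-G^\tp G:E-G_*\cdot(G_*-GZ)\Big).
\]
The field $\dv(B\otimes w\xi-w\xi\otimes B)$ is divergence free, and $\dot\psi^\ve=G_*\cdot p$. Therefore
\[
\frac d{dt}\int w\,\xi\cdot\nabla\psi^\ve=\int w\big(a\xi+\dot\xi-(\xi\cdot\nabla)B\big)\cdot\nabla\psi^\ve-\dv(w\xi)\,G_*\cdot p .
\]
In the difference of the two identities, the terms containing $G_*$ are
\[
w\big(-|G_*|^2+G_*\cdot(PZ+\varrho p)\big)\le\tfrac14w|PZ+\varrho p|^2 .
\]
Admissibility gives $\dot\xi-(\xi\cdot\nabla)B=\dot\gamma\nu+\gamma(E_{\nu\nu}\nu-2E\nu)$. Inserting $G=P+\gamma p\otimes\nu$, we find
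\[
G^\tp G:E+\big(\dot\xi-(\xi\cdot\nabla)B\big)\cdot G^\tp p=P^\tp P:E+\gamma E_{\nu\nu}\,p\cdot P\nu+\dot\gamma\,\nu\cdot G^\tp p .
\]
The resulting upper bound is linear in the Gram matrix of $(G,p)$, with continuous coefficients. We integrate in time and let $\ve\to0$. The last identity in \eqref{algebra} turns the result into \eqref{defQ}.
\end{proof}

We shall often use
\begin{equation}\label{young}
\tfrac14|PZ+\varrho p|^2\le\tfrac23|Z|^2\fe+\varrho^2|p|^2 .
\end{equation}
For $\xi=B=0$ we have $\fe=1$ and
\begin{equation}\label{trivial}
Q\le\partial_t\Phi+\tfrac12|\nabla\Phi|^2 .
\end{equation}
The next lemma is a weighted form of the estimate in \cite{FLS}. Let $d$ be the signed distance to $\Gamma_t$, positive in $\Omega_t^+$.

\begin{Lemma}\label{lem:tubular}
Let $\rho(t)>0$ satisfy $|\rho'|\le C/\rho$. Suppose that near $\supp w\cap\{|d|\le2\rho\}$ the flow and $d$ are smooth, with $|\nabla^a\partial_t^bd|\le C\rho^{1-a-2b}$ for $a+2b\le3$, also along the normal segments to $\Gamma_t$. Let $\xi=\bar\gamma(d/\rho)\nabla d$. Then there is an admissible $B$ for which
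\[
Q\le\Big(\partial_t\Phi+\tfrac23|\nabla\Phi|^2+C\rho^{-1}|\nabla\Phi|+C\rho^{-2}\Big)\fe .
\]
\end{Lemma}

\begin{proof}
Take $B=-\partial_td\,\nabla d$ on $\{|d|\le\rho\}$, and cut it off in $\{|d|\le2\rho\}$. Then $\dot d=0$ near $\supp\gamma$. Also $\rho|B|+\rho^2|\nabla B|\le C$ and $|\dot\gamma|\le C\zeta/\rho^2$. Since $\partial_td=\Delta d$ on $\Gamma_t$, the function $\varrho=\gamma(\Delta d-\partial_td)+\bar\gamma'(d/\rho)/\rho$ satisfies $\varrho^2\le C\zeta/\rho^2$. Now use \eqref{defQ} and \eqref{young}.
\end{proof}

\subsection{Reduction to one singular time}

We say that the limit is \emph{exact} at time $t$ if
\[
\psi(t)=\sigma\mathbf 1_{\Omega_t^+},\qquad\mu_t=\sigma\CH^{m-1}\llcorner\Gamma_t .
\]
The main step is the following.

\begin{Proposition}\label{prop:restart}
If the limit is exact at time $t_0$, then it is exact on $[t_0,t_0+t_*]$ for some $t_*>0$.
\end{Proposition}

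\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:restart}]
By \eqref{prepared} and $|\nabla\psi(0)|\le\mu_0$, the limit is exact at time $0$. Suppose that it is exact on $[0,t_0)$. By continuity $\psi(t_0)=\sigma\mathbf 1_{\Omega_{t_0}^+}$, so $\mu_{t_0}\ge\sigma\CH^{m-1}\llcorner\Gamma_{t_0}$. Huisken's monotonicity formula \cite{Hui} gives
\begin{equation}\label{ratio}
\CH^{m-1}(\Gamma_t\cap B_R(x))\le CR^{m-1}.
\end{equation}
As there are only finitely many singular points, the area of $\Gamma_t$ is continuous in $t$. Since $\mu_t(\Omega)$ is nonincreasing, $\mu_{t_0}(\Omega)\le\sigma\CH^{m-1}(\Gamma_{t_0})$. Hence the limit is exact at $t_0$.

By Proposition \ref{prop:restart}, the limit is exact at all times, and so it does not depend on the subsequence. This proves (ii). It also proves (i), because $F(u^\ve)\to0$ in $L^1$. Finally,
\[
\frac12\int_\Omega\Big(\sqrt\ve|\nabla u^\ve|-\sqrt{2F(u^\ve)/\ve}\Big)^2dx\le\int_\Omega\big(e_\ve-|\nabla\psi^\ve|\big)\,dx\to0
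\]
by lower semicontinuity of the total variation. This gives (iii).
\end{proof}

From now on we shift time so that $t_0=0$. A spherical singular point at time $0$ is an isolated point of $\Gamma_0$, and the flow is empty near it for small $t>0$. We discard these points. To prove Proposition \ref{prop:restart}, it suffices to show the following for small $t>0$:
\begin{itemize}
\item[(R1)] $\mu_t=|\nabla\psi(t)|$, and this measure is concentrated on $\Gamma_t$;
\item[(R2)] every component of $\Omega\setminus\Gamma_t$ has volume at least $c$.
\end{itemize}
Indeed, by (R1) the function $|\psi(t)-\sigma\mathbf 1_{\Omega_t^+}|$ equals $0$ or $\sigma$ on each component. Its $L^1$ norm tends to $0$ with $t$, so by (R2) it vanishes for small $t$.

If there is no cylindrical singularity at time $0$, then (R2) is clear. Lemma \ref{lem:tubular}, with $w=1$ and constant $\rho$, and Gronwall's inequality give $\fe=0$. This forces $\gamma=1$ and $|J|=1$, which is (R1). The rest of the paper treats cylindrical singularities.

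\section{The arrival time near a nondegenerate singularity}

\subsection{Known facts and the expansion}

Let $(0,0)$ be as in Definition \ref{def:nondeg}, and write $x=(x',x'')\in\R^{j+1}\times\R^k$. By \cite[Theorem 1.1]{SWX}, in a space-time neighborhood of $(0,0)$ the flow is mean convex, noncollapsed, and smooth except at $(0,0)$. So on a small closed ball $\bar B_{r_0}$ we have $\Gamma_t=\{U=t\}$, where $U$ is continuous and $U(0)=0$. Away from the origin $U$ is smooth, and
\begin{equation}\label{lsf}
\Pi:\nabla^2U=-1,\qquad \nu=\frac{\nabla U}{|\nabla U|},\qquad H=-\dv\nu=\frac1{|\nabla U|}.
\end{equation}

For noncollapsed flows, Haslhofer and Kleiner \cite[Theorems 1.8 and 1.10]{HK} proved two local estimates. First, a bound $H\le1/r$ at one point gives smoothness, with scale-invariant bounds on all derivatives of the curvature, in a parabolic ball of radius $cr$. Second, the smallest principal curvature is at least $-o(1)H$ as $H\to\infty$. The first estimate shows that $H\to\infty$ as $x\to0$, and that
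\begin{equation}\label{HK}
|\nabla^lU|\le C_lH^{l-2}\quad(l\ge2).
\end{equation}
In particular $U\in C^{1,1}$ and $\nabla U(0)=0$. Put
\[
U_0=-\frac{|x'|^2}{2j},\quad W=U-U_0,\quad S=x\cdot\nabla U-2U,\quad h=|x''|^2-\frac kj|x'|^2,\quad L_x=-\log|x|^2 .
\]
By parabolic regularity, the expansion in Definition \ref{def:nondeg} holds with all derivatives. Solving it for the time gives
\begin{equation}\label{normalform}
2L_\lambda\lambda^{-2}W(\lambda\,\cdot)\to h\quad\text{in }C^\infty_{loc}(\{x'\ne0\})\quad\text{as }\lambda\to0 .
\end{equation}
Together with the $C^{1,1}$ bound, this gives $\nabla U=-x'/j+o(|x|)$.

The flow for $t>0$ lies in a cusp around the axis $\{x'=0\}$, where \eqref{normalform} gives no information. We need the following expansions, which are uniform in the direction of $x$.

\begin{Proposition}\label{prop:U}
As $x\to0$,
\begin{gather}
\nabla''U=\frac{x''+o(|x|)}{L_x},\qquad U=U_0+\frac{h+o(|x|^2)}{2L_x},\qquad \nabla U=-\frac{x'}j+o\Big(\frac{|x|}{\sqrt{L_x}}\Big),\label{U1}\\
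S=\frac{h+o(|x|^2)}{L_x^2}.\label{U2}
\end{gather}
\end{Proposition}

The linearization of \eqref{lsf} is
\[
\CA\phi=\Pi:\nabla^2\phi-2H\,\nabla^2U(\nu,\Pi\nabla\phi).
\]
By translation and scaling invariance, $\CA\partial_iU=\CA S=0$. Along the flow we have $\Pi:\nabla^2=\Delta_{\Gamma_t}-\partial_t$. By \eqref{HK}, this operator and $\CA$ are uniformly parabolic on $B_{c/H(x)}(x)$ after rescaling. So the usual interior estimates hold on these balls.

\subsection{Proof of the expansion}

We first show that limits off the axis extend to the axis.

\begin{Lemma}\label{lem:cone}
Let $\phi\in C(\bar B_{r_0})$ satisfy $\phi(0)=0$, and $\CA\phi=0$ away from $0$. Let $\phi_i=\phi(\lambda_i\,\cdot)/a_i$, where $\lambda_i\to0$ and $a_i\ge\lambda_i^{5/2}$. Suppose that:
\begin{itemize}
\item[(a)] $\phi_i\to\phi_\infty$ locally uniformly on $\{x'\ne0\}$, where $\phi_\infty$ is a polynomial of degree at most $2$ with $\phi_\infty(0)=0$;
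\item[(b)] for each small $\eta>0$, $|\phi_i|\le C_\eta(|x|^{1/2}+|x|^{5/2})$ on $\{|x'|=\eta|x|\}$.
\end{itemize}
Then $\phi_i\to\phi_\infty$ uniformly on the unit sphere.
\end{Lemma}

\begin{proof}
It suffices to consider $x_i\to x_0$ with $|x_0|=1$ and $x_0'=0$. Given $\kappa>0$, choose $M\ge1$ such that $|\phi_\infty-\phi_\infty(x_0)|\le\kappa+M|x-x_0|^3$. Let $\rho=(|x-x_0|^2+\rho_0^2)^{1/2}$, where $M\rho_0^3=\kappa$.

We work with $U_i=\lambda_i^{-2}U(\lambda_i\,\cdot)$ and its operator $\CA$. From $\CA\nabla U_i=0$ and \eqref{lsf},
\[
\CA|\nabla U_i|=H\,|\Pi\nabla^2U_i\Pi|^2\ge\frac H{m-1}.
\]
The Hessian of $U_i$ is bounded, so
\[
\CA\rho^3\le C(\rho+H\rho^2),\qquad \CA(\rho^2|\nabla U_i|)\ge\frac{H\rho^2}{m-1}-C(\rho+|\nabla U_i|).
\]
Hence there are $C_1,c_1>0$ such that $b=\rho^3-C_1\rho^2|\nabla U_i|$ satisfies $\CA b<0$ and $b\ge\rho^3/2$ wherever $|\nabla U_i|\le c_1\rho$. Since $\nabla U=-x'/j+o(|x|)$, this condition holds on the cone
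\[
\{|x'|\le\eta|x|,\ |x|\le r_1/\lambda_i\},
\]
provided that $\eta$ and $r_1$ are small in terms of $\rho_0$.

For large $i$ we have $|\phi_i-\phi_\infty(x_0)|\le2\kappa+M\rho^3$ on the boundary of this cone. On the lateral part, use (b) for small and for large $|x|$, and (a) in between. On the outer part, use $|\phi_i|\le C\lambda_i^{-5/2}$. The maximum principle gives $|\phi_i-\phi_\infty(x_0)|\le2\kappa+2Mb$ in the cone. Thus $\limsup|\phi_i(x_i)-\phi_\infty(x_0)|\le4\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:U}]
\emph{Step 1: proof of \eqref{U1}.}
Apply Lemma \ref{lem:cone} to the components of $\nabla''U$, with $a_i=\lambda_i/L_{\lambda_i}$. Its hypotheses follow from \eqref{normalform}, and we get the first formula. The second follows by integrating from $(x',0)$ to $x$, since $W(x',0)$ is given by \eqref{normalform} and $L_x$ varies slowly. On $B_{2|x|}$, the function $W-h/(2L_x)$ is $o(|x|^2/L_x)$ and has bounded Hessian. Interpolation gives the third formula.

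\emph{Step 2: the neutral part of $S$.}
On $\{x'\ne0\}$ use the variables $\tau=-\log(-U_0)$ and $(\vartheta,y)=e^{\tau/2}x\in\mathcal C$, and write $\tilde\phi=e^\tau\phi$. Let $\nu_0$ and $\CA_0$ be the normal and the operator associated with $U_0$. Then
\[
\CA_0\phi=(\CL-\partial_\tau)\tilde\phi,\qquad \CL=\Delta_{\mathcal C}-\tfrac12y\cdot\nabla_y+1,\qquad\tilde S=-2\partial_\tau\tilde W .
\]
The operator $\CL$ is self-adjoint for the Gaussian product $\langle\cdot,\cdot\rangle$ and has a basis of polynomial eigenfunctions. Its nonzero eigenvalues have modulus at least $\min\{1/2,1/j\}$. Its kernel is spanned by the functions $\vartheta_ay_b$ and $y_ay_b-2\delta_{ab}$; see \cite[Section 2.1]{SX}. So if $\tilde\phi\in\ker\CL$ is independent of $\tau$, then $\phi$ is a quadratic form in $x$.

Equation \eqref{lsf} can be written as $\Pi:\nabla^2W=|\nu''|^2/j$, where $\nu''=H\nabla''U$. On $\{|y|\le\tau^{1/4}\}$ we have $H\asymp e^{\tau/2}$ by \eqref{U1}. The interior estimates, applied first to $\nabla''U$ and then to $W$, give
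\[
e^\tau|W|+e^{\tau/2}|\nabla W|+|\nabla^2W|\le C(1+|y|)^2/\tau .
\]
Therefore
\[
\CA_0W=(\nu\otimes\nu-\nu_0\otimes\nu_0):\nabla^2W+|\nu''|^2/j
\]
is bounded by $C(1+|y|)^4/\tau^2$ in this region. By \eqref{normalform}, $\tau^2\CA_0W$ converges locally uniformly on $\mathcal C$ as $\tau\to\infty$.

Let $\chi$ be a cutoff on the scale $|y|\sim\tau^{1/5}$, and let $\varphi\in\ker\CL$. Then
\[
\langle\partial_\tau\tilde W,\chi\varphi\rangle=\langle\tilde W,\CL(\chi\varphi)\rangle-\langle\CA_0W,\chi\varphi\rangle .
\]
The first term on the right decays faster than any power of $\tau$. By dominated convergence,
\begin{equation}\label{neutral}
\lim_{\tau\to\infty}\tau^2\langle\tilde S,\chi\varphi\rangle\quad\text{exists and is finite.}
\end{equation}

\emph{Step 3: blow-up limits of $S$.}
Let $\alpha=1/(2j)$. Suppose that $\lambda_i\to0$, that $b_i\ge L_{\lambda_i}^{-2}$, and that $S_i=S(\lambda_i\,\cdot)/(\lambda_i^2b_i)$ satisfies
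\begin{equation}\label{envelope}
|S_i|\le C\max\{|x|^{2-\alpha},|x|^{2+\alpha}\}.
\end{equation}
A subsequence converges smoothly on $\{x'\ne0\}$ to a solution of $\CA_0S_\infty=0$. We have $|\tilde S_\infty|\le C(1+|y|)^3e^{\alpha|\tau|/2}$ for all $\tau\in\R$. This bound forces every mode with a nonzero eigenvalue to vanish. Hence $\tilde S_\infty$ is a fixed element of $\ker\CL$, and $S_\infty$ is a quadratic form. By Lemma \ref{lem:cone}, the convergence is uniform on the unit sphere. Moreover,
\begin{equation}\label{proj}
\langle\tilde S_\infty,\varphi\rangle=\lim_{i\to\infty}b_i^{-1}\langle\tilde S,\chi\varphi\rangle\big|_{\tau=L_{\lambda_i}}\qquad(\varphi\in\ker\CL).
\end{equation}

\emph{Step 4: proof of \eqref{U2}.}
The function $b(x)=|S(x)|/|x|^2$ is bounded. Suppose that $b(x_i)L_{x_i}^2\to\infty$. Let $\bar x_i$ maximize $b(x)\exp(-\alpha|\log(|x|/|x_i|)|)$, and put $\lambda_i=|\bar x_i|$ and $b_i=b(\bar x_i)$. Then \eqref{envelope} holds by the triangle inequality. Also $b_iL_{\lambda_i}^2\ge c\,b(x_i)L_{x_i}^2\to\infty$, so $\lambda_i\to0$. By \eqref{neutral} and \eqref{proj}, $S_\infty=0$. This contradicts $|S_i(\bar x_i/\lambda_i)|=1$.

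Thus $b(x)\le CL_x^{-2}$, and Step 3 applies to any sequence $\lambda_i\to0$ with $b_i=L_{\lambda_i}^{-2}$. By \eqref{neutral} and \eqref{proj}, the limit does not depend on the sequence. So $S=(h_1+o(|x|^2))/L_x^2$ for some quadratic form $h_1$. Then
\[
W(x)=\int_0^1S(\lambda x)\,\lambda^{-3}\,d\lambda=\frac{h_1+o(|x|^2)}{2L_x},
\]
and \eqref{U1} gives $h_1=h$.
\end{proof}

\subsection{The flow just after the singularity}

For small $t>0$ we set
\begin{equation}\label{variables}
L=-\log t,\qquad v=\sqrt{L/t},\qquad z=\frac{|x|^2}{2tL},\qquad s=\frac Ut,\qquad \cos\theta=\frac{x\cdot\nu}{|x|},
\end{equation}
with $\theta\in[0,\pi]$. Let
\[
\CT_t=\{3/4\le z\le5,\ s\ge1/8\}.
\]
From now on, $o(1)$ denotes a quantity that tends to zero uniformly as $t\to0$.

\begin{Lemma}\label{lem:shell}
We have $s\le z+o(1)$ on $\{z\le5\}$. On $\CT_t$,
\begin{gather}
|\nabla U|^2=\frac{2t}j\big(z-s+o(1)\big),\qquad S=\frac{2t}L\big(z+o(1)\big),\qquad|\nabla S|=o(1)\frac{tH}L,\label{shell1}\\
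\cos\theta=\frac{(2U+S)H}{|x|}\asymp\frac Hv,\qquad\cos\theta\ge\frac c{\sqrt L},\qquad|\nabla\nu|+|\nabla\log\cos\theta|\le CH.\label{shell2}
\end{gather}
\end{Lemma}

\begin{proof}
For $z\asymp1$ we have $L_x/L\to1$. So \eqref{U1} gives
\[
s=z-(1+o(1))\frac{|x'|^2}{2jt}+o(1)\qquad\text{on }\{z\le5\}.
\]
In particular $|x'|\le C\sqrt t$ on $\CT_t$. The first two formulas in \eqref{shell1} now follow from Proposition \ref{prop:U}. The ball $B_{c/H(x)}(x)$ has radius at most $C\sqrt t$, so by \eqref{U2} the oscillation of $S$ on it is $o(t/L)$. The interior estimate gives the bound on $\nabla S$. Finally, \eqref{shell2} follows from $x\cdot\nabla U=2U+S$, from \eqref{HK} and \eqref{shell1}, and from $H\ge c/\sqrt t$.
\end{proof}

Let $f(r)$, with $r=|y'|$ and $y'\in\R^{j+1}$, be the profile of the rotationally symmetric translator of unit speed. This translator is called the bowl.

\begin{Lemma}\label{lem:bowl}
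Let $t_i\to0$ and $x_i\in\CT_{t_i}$, with $\cos\theta(x_i)\ge c_0>0$. Then $z-s\to0$ at $(x_i,t_i)$. Put $v_i=|x_i|/(2U(x_i))$. Along a subsequence, $x_i/|x_i|\to e\in\{0\}\times\R^k$ and
\[
U_i(y):=v_i^2\big(U(x_i+y/v_i)-U(x_i)\big)\to e\cdot y-f(|y'-y_0'|)+f(|y_0'|)\quad\text{in }C_{loc}^\infty(\R^m)
\]
for some $y_0'\in\R^{j+1}$.
\end{Lemma}

\begin{proof}
By \eqref{shell2} we have $H(x_i)\asymp v\asymp v_i$. So $z-s\to0$ by \eqref{shell1}, and $U_i$ is locally bounded in $C^{1,1}$. The identity $x\cdot\nabla U=2U+S$ gives $e\cdot\nabla U_\infty=1$ for any limit $U_\infty$. In particular $|\nabla U_\infty|\ge1$, so the convergence is smooth by \eqref{HK}. Since $v_i|x_i|\asymp L$, the first formula in \eqref{U1} shows that $U_\infty$ is constant in the directions of $\{0\}\times\R^k$ orthogonal to $e$. Thus $U_\infty=e\cdot y-f_\infty(y')$.

The graph of $f_\infty$ is a unit speed translator in $\R^{j+2}$. It is noncollapsed, and it is convex by the second estimate of \cite{HK} quoted above. As it is noncompact and not flat, its tangent flow at time $-\infty$ is a cylinder $S^l\times\R^{j+1-l}$ with $1\le l\le j$ \cite[Theorem 1.14]{HK}.

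By Huisken's monotonicity formula, the Gaussian density of this cylinder is at most that of the singular point $(0,0)$, which is the density of $S^j$. The density of $S^l$ is strictly decreasing in $l$ \cite{Stone}. Hence $l=j$. An ancient flow asymptotic to $S^j\times\R$ is a round cylinder, a bowl, or a compact oval \cite{CHH,CHHW}. So the graph is a bowl.
\end{proof}

\section{Outer estimates}

We return to Proposition \ref{prop:restart}. Choose a function $\mathsf r$ on $\Omega$ that equals the distance to the set of cylindrical singular points of $\Gamma_0$ near that set. We require that $\mathsf r$ be smooth and positive elsewhere, with $|\nabla\mathsf r|\le1$. Extend $z$ to $\Omega$ by $z=\mathsf r^2/(2tL)$.

We use three weights
\[
w_i=\chi_i(z)^2e^{\Phi_i},\qquad e^{\Phi_i}=t^{-\frac{m-1}2-\varphi_i(z)}\qquad(i=0,1,2).
\]
The smooth cutoffs $\chi_i$ take values in $[0,1]$ and vanish outside the sets listed below.
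\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
i&\varphi_i(z)&\chi_i=1\text{ on}&\text{transition set }I_i\\\hline
0&-\frac14&[0,\frac67]&[\frac67,\frac9{10}]\\
1&\frac z2-\frac23&[\frac45,3]&[\frac34,\frac45]\cup[3,4]\\
2&\frac{2z}3-1&[\frac65,\infty)&[\frac{11}{10},\frac65]
\end{array}
\]
The tips of $\Gamma_t$ lie near $z=1$, so only $w_1$ sees them. We take
\[
\xi_0=0,\qquad\xi_2=\bar\gamma\big(d/(c_2\sqrt t)\big)\nabla d,
\]
with a small constant $c_2$. The field $\xi_1$ is constructed in Section \ref{sec:inner}. We write $\fe_i=1-\xi_i\cdot J$ and
\[
\CE_i(t)=\CE[w_i,\xi_i](t),\qquad \mathcal R_i(t)=\frac Lt\int_{\{z\in I_i\}}e^{\Phi_i}\fe_i\,d\mu_t .
\]

\begin{Lemma}\label{lem:mass}
If $R^2\ge t\ge0$, then $\mu_t(\{\mathsf r\le R\})\le CR^{m-1}$.
\end{Lemma}

\begin{proof}
Use \eqref{trivial} with $\Phi=-\sqrt{1+\mathsf r^2/R^2}$. Then $Q\le R^{-2}$, so $\int e^\Phi d\mu_t\le C\int e^\Phi d\mu_0$. The limit is exact at time $0$, so the last integral is at most $CR^{m-1}$ by \eqref{ratio}.
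\end{proof}

\begin{Proposition}\label{prop:outer}
For $i=0,2$ and small $0<t_1<t_2$,
\begin{equation}\label{almostmonotone}
\CE_i(t_2)-\CE_i(t_1)\le C\int_{t_1}^{t_2}\mathcal R_i\,dt .
\end{equation}
Moreover $\CE_0(t)+\CE_2(t)\le Ct^{1/6}$ for small $t$.
\end{Proposition}

\begin{proof}
On the transition sets we have $|\partial_tz|+|\nabla z|^2\le C/t$. Since $\Phi_0$ is constant in space and decreasing in time, the claims for $i=0$ follow from \eqref{trivial} and Lemma \ref{lem:mass}.

For $i=2$, fix a small $a\ge0$ and let $t'=t+a$. We use the shifted weight $w_2(x,t')$ and the width $\rho=c_2\sqrt{t'}$. Let us check the hypotheses of Lemma \ref{lem:tubular}. They are clear away from the singular points.

Let $x\in\Gamma_t$ lie in a small fixed ball around a singular point, with $z(x,t')\ge21/20$. The quantity $q=|x|^2/(2L_x)$ increases with $|x|$, so $q\ge(21/20-o(1))t'$. Since $U(x)=t\le t'$, formula \eqref{U1} gives $|x'|^2\ge cq$. Hence $|\nabla U(x)|\ge c\sqrt q\ge c\sqrt{t'}$. By \eqref{HK}, the flow is a single graph with scale-invariant bounds in a parabolic ball of radius $c\sqrt{t'}$ around $(x,t)$. If $c_2$ is small, this gives the required bounds on $d$.

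Now $\Phi_2(x,t')=\mathsf r^2/(3t')-\frac{m-3}2\log t'$, and $m\ge3$. Where $\chi_2=1$, Lemma \ref{lem:tubular} gives
\[
Q\le\Big(-\frac{\mathsf r^2}{27\,t'^2}+\frac{C\mathsf r}{t'^{3/2}}+\frac C{t'}\Big)\fe\le0,
\]
because $\mathsf r^2/t'\ge2|\log t'|$ is large. On the transition set it gives $wQ\le C|\log t'|\,t'^{-1}e^{\Phi_2}\fe$. Taking $a=0$ proves \eqref{almostmonotone}.

For $a>0$, all the fields are smooth up to $t=0$, and the relative energy vanishes at $t=0$ by exactness. On the transition set we have $\varphi_2\le-1/5$. By Lemma \ref{lem:mass}, the relative energy at time $t$ is therefore at most
\[
C\int_0^{t+a}|\log t'|^{\frac{m+1}2}\,t'^{-4/5}\,dt'\le C(t+a)^{1/6}.
\]
Letting $a\to0$ completes the proof.
\end{proof}

\section{Inner estimate}\label{sec:inner}

This section proves the following.

\begin{Proposition}\label{prop:inner}
With $\xi_1$ defined by \eqref{xi1} below, \eqref{almostmonotone} also holds for $i=1$.
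\end{Proposition}

For small $t$, the support of $w_1$ is a union of disjoint shells, one around each singular point. We treat one of them, centered at $0$. We may assume that $\{U>t\}$ is the phase $\Omega_t^+$ there. Otherwise we replace $(\psi,p,J)$ by $(\sigma-\psi,-p,-J)$, which changes the sign of $\xi_1$. We write
\[
\Phi=\Phi_1=\frac{|x|^2}{4t}-\frac12\Big(m-\frac73\Big)\log t,\qquad\Lambda=|\nabla\Phi|=\frac{|x|}{2t}\asymp v .
\]

\subsection{Construction of the calibration}

Fix $\ell_0>0$ and $\beta\in C_c^\infty(\R)$ such that
\[
\beta(\ell)=\ell\ \text{ for }|\ell|\le\ell_0,\qquad|\beta|\le\tfrac1{10},\qquad-\tfrac1{10}\le\beta'\le1 .
\]
The constants $c_0,\kappa\in(0,1)$ and $K\ge1$ will be chosen in this order, and then $t$ is taken small. Until they are fixed, $C$ does not depend on them, unless we say otherwise.

Let $\ell=\frac L2(s-1)$. Near a tip, $\ell$ measures the distance to $\Gamma_t$ in units of the curvature radius. Define
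\begin{equation}\label{xi1}
\gamma=\bar\gamma\big(\kappa\ell/\sqrt L\big),\qquad\xi_1=\gamma\nu,\qquad\omega=\gamma-\bar\gamma(\ell/\ell_0).
\end{equation}
On $\supp\gamma$ we have $s=1+o(1)$. Also $0\le\omega\le\gamma$, and $\omega=\gamma$ for $|\ell|\ge\ell_0$. As a function of $\ell$, $\omega$ is nonnegative with bounded second derivative, so $|\partial_\ell\omega|^2\le C\omega$.

Let $g$ be the function from Lemma \ref{lem:profile}. On $\CT_t$ define
\begin{equation}\label{fields}
\begin{gathered}
B_0=\Big(1-\frac{\beta(\ell)}L\Big)\frac{s\,x}{2U+S},\qquad Y=-\delta\,\frac{\Pi x}{2t},\qquad X=-\frac{4\cos^2\theta}{Lt}\,\Pi x,\\
\delta=\frac A{L+A},\qquad A=Kg(\cos\theta)+\tan^2\theta .
\end{gathered}
\end{equation}
The velocity field is
\[
B=\eta(s)(B_0+Y),
\]
where $\eta$ is a cutoff with $\eta=0$ for $s\le1/7$ and $\eta=1$ for $s\ge1/4$. Where $\eta=1$ we have
\begin{equation}\label{transport}
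B\cdot\nabla U=(1-\beta/L)\,s,\qquad\dot s=-\frac{\beta s}{Lt}.
\end{equation}
So $(\xi_1,B)$ is admissible. The null Lagrangian is $e^\Phi V\cdot J$, where
\[
V=e^{-\Phi}\dv\big(e^\Phi\omega\,(\nu\otimes X-X\otimes\nu)\big).
\]

\begin{Lemma}\label{lem:pointwise}
Let $Q$ be given by \eqref{defQ} for $(\xi_1,B)$ and the weight $e^\Phi$. For suitable $\kappa$ and $K$ and all small $t$,
\[
Q+V\cdot J\le0\qquad\mu\text{-a.e. on }\{3/4\le z\le4\}.
\]
\end{Lemma}

Outside $\CT_t$ we have $\xi_1=B=V=0$, and the inequality follows from \eqref{trivial}. We split $\CT_t$ into the \emph{neck region} $\{\cos\theta\le c_0\}$ and the \emph{tip region} $\{\cos\theta\ge c_0\}$.

\subsection{Estimates valid in both regions}

Write $B_0=(1-\epsilon)x/(2t)$, so that
\[
1-\epsilon=\Big(1-\frac\beta L\Big)\Big(1-\frac S{2U+S}\Big).
\]
Lemma \ref{lem:shell} gives $L\epsilon=z/s+\beta+o(1)$ and $|x|\,|\nabla(S/(2U+S))|=o(1)$. We also have
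\[
\frac{|x|}L\nabla\ell=\frac{2U+S}{2t\cos\theta}\,\nu,
\]
and $|s-1|\le C/L$ on $\supp\beta$. Hence
\begin{equation}\label{B0}
\begin{aligned}
2t(\partial_t\Phi+B_0\cdot\nabla\Phi)&=\tfrac73-m-z\big(z/s+\beta\big)+o(1),\\
2t\nabla B_0&=I-\frac{\beta'}{\cos\theta}\,\frac x{|x|}\otimes\nu+o(1).
\end{aligned}
\end{equation}

Since $|\beta|\le|\ell|$, formula \eqref{transport} gives $|\dot\gamma|\le C\zeta/t$. It also gives
\[
\varrho=\gamma H\big((1-\beta/L)s-1\big)+\bar\gamma'\big(\kappa\ell/\sqrt L\big)\frac{\kappa\sqrt L}{2tH}.
\]
On $\supp\gamma$ we have $|(1-\beta/L)s-1|\le C|\ell|/L\le C\sqrt\zeta/(\kappa\sqrt L)$. Using $H\asymp v\cos\theta$ and $|J\cdot\nu|\le|p|(|P\nu|+|p|)$, we obtain
\begin{equation}\label{errors}
|\dot\gamma\,J\cdot\nu|+\varrho^2|p|^2\le\frac Ct\big(\kappa^{-2}+\kappa^2\tan^2\theta\big)\CN .
\end{equation}

Next, since $X\cdot\nabla\omega=0$,
\[
V=\omega(\dv X+X\cdot\nabla\Phi)\nu+\omega\big((X\cdot\nabla)\nu-(\nu\cdot\nabla)X\big)-\big(\nu\cdot\nabla\omega+\omega(\nu\cdot\nabla\Phi-H)\big)X .
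\]
We use the identities
\[
\Pi:\nabla(\Pi x)=m-1+(x\cdot\nu)H,\qquad\Pi(\nu\cdot\nabla)(\Pi x)=-(x\cdot\nu)(\nu\cdot\nabla)\nu,
\]
together with \eqref{shell2} and $|\nabla\omega|\le C\sqrt\omega\,v/\cos\theta$. They give
\begin{equation}\label{V}
\begin{gathered}
2t\,V\cdot\nu=-8\omega\,\mathsf h,\qquad\mathsf h=\cos^2\theta\Big(z+\frac2L\,\Pi x\cdot\nabla\log\cos\theta+o(1)\Big),\\
t|\Pi V|\le C\sqrt\omega\,\cos\theta\,\big(\sin\theta+v^{-1}|(\nu\cdot\nabla)\nu|\big).
\end{gathered}
\end{equation}
In particular $|\mathsf h|\le C$, and $V=0$ where $\omega=0$. By \eqref{algebra}, $J\cdot\nu\ge\frac12|p|^2-\CN$ and $|\Pi J|\le|P||p|$. Wherever $\omega\mathsf h>0$, Young's inequality therefore gives
\begin{equation}\label{hardy}
2t\,V\cdot J\le-2\omega\mathsf h|p|^2+C\CN+\frac{t^2|\Pi V|^2}{\omega\mathsf h}\,\fe .
\end{equation}

\subsection{The neck region}

Let $\cos\theta\le c_0$. By \eqref{shell2}, $|\Pi x\cdot\nabla\log\cos\theta|\le CL\cos\theta$. So $\mathsf h\ge\frac12\cos^2\theta$ if $c_0$ is small. Then \eqref{V} and \eqref{hardy} give $V\cdot J\le C\fe/t$.

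Where $\eta\ne1$ we have $z-s\ge1/2$. There $\cos\theta\asymp L^{-1/2}$ and $\delta\ge c$, by Lemma \ref{lem:shell}. Let $\delta_*=1-\eta(1-\delta)\in[\delta,1]$. Then
\[
B=(1-\delta_*)\frac x{2t}+R,\qquad|R|\le C\Lambda\big(L^{-1}+\delta\cos\theta\big).
\]
Lemma \ref{lem:profile} and \eqref{shell2} give $|\nabla\delta|\le C\delta H$, with $C$ independent of $K$. Together with \eqref{B0} this yields
\[
|\nabla B|\le C\delta\Lambda^2\cos\theta+\frac C{t\cos\theta}.
\]
Moreover,
\[
\dot\Phi+\tfrac23|Z|^2\le-\delta_*\Lambda^2+\tfrac23\delta_*^2\Lambda^2+C\Lambda|R|\le-\tfrac13\delta\Lambda^2+C\Lambda|R| .
\]
Combining these bounds with \eqref{young} and \eqref{errors}, we get
\begin{equation}\label{neck}
Q+V\cdot J\le\Big(-\big(\tfrac13-Cc_0\big)\delta\Lambda^2+\frac Ct\big(\kappa^{-2}+\kappa^2\tan^2\theta\big)\Big)\fe .
\end{equation}

Fix $c_0$ so that $Cc_0\le1/6$. Since $g\ge1$ and $\tan^2\theta\le CL$, for small $t$ we have
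\[
\delta\Lambda^2\ge\frac ct\min\{A,L\}\ge\frac ct\big(K+\tan^2\theta\big).
\]
Now fix $\kappa$ small. Then the right side of \eqref{neck} is nonpositive for every sufficiently large $K$.

\subsection{The tip region}

Let $\cos\theta\ge c_0$. In this subsection $C$ may depend on $c_0$ and $\kappa$, but not on $K$. By Lemma \ref{lem:bowl}, $s=z+o(1)$. In particular $z=1+o(1)$ wherever $\gamma$ or $\beta$ is nonzero. The same lemma allows us to evaluate scale-invariant quantities, up to $o(1)$, on the level sets of $e\cdot y-f(r)$. On these level sets,
\[
\tan\theta=f'(r),\qquad\nu=\cos\theta\,e-\sin\theta\,e_r,\qquad\bt=\sin\theta\,e+\cos\theta\,e_r,\qquad\Pi e=\sin\theta\,\bt .
\]
We write $\theta'=d\theta/dr$. By Lemma \ref{lem:profile}, $0<\theta'<1/2$ for $r>0$.

\emph{Step 1: the null Lagrangian.}
On $\supp\omega$ we have
\[
L^{-1}\,\Pi x\cdot\nabla\log\cos\theta=-\theta'\sin^2\theta+o(1).
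\]
Hence $\mathsf h\ge\frac12\cos^4\theta$. On the bowl, $|(\nu\cdot\nabla)\nu|=\theta'\sin\theta$. So \eqref{V} and \eqref{hardy} give
\begin{equation}\label{tip1}
2t\,V\cdot J\le-\cos^4\theta\;\omega|p|^2+C\CN+\big(C\sin\theta+o(1)\big)\fe .
\end{equation}

\emph{Step 2: the dilation and the normal compression.}
By \eqref{defD}, \eqref{algebra} and \eqref{B0},
\[
2t\,\CD[B_0]\le(m-3)\fe+\CN+(1-\beta')T+\big(C\sin\theta+o(1)\big)\fe .
\]
The term $(1-\beta')T$ vanishes for $|\ell|\le\ell_0$. For $|\ell|\ge\ell_0$ we have $\omega=\gamma$, so \eqref{algebra} gives $T\le\fe+\frac14\omega|p|^2$. We use this bound when $\cos^4\theta\ge1/3$. Otherwise we use $T\le2\fe\le C\sin\theta\,\fe$. In all cases,
\[
(1-\beta')T\le\tfrac{11}{10}\fe+\cos^4\theta\;\omega|p|^2+C\sin\theta\,\fe .
\]
By \eqref{B0} and $z\ge3/4$, we also have
\[
2t(\partial_t\Phi+B_0\cdot\nabla\Phi)\le\tfrac73-m-\tfrac34+\tfrac1{10}+o(1).
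\]
The constants add up to $\frac73-3-\frac34+\frac1{10}+\frac{11}{10}=-\frac{13}{60}$. Adding \eqref{tip1}, we obtain
\begin{equation}\label{tip2}
2t\Big((\partial_t\Phi+B_0\cdot\nabla\Phi)\fe+\CD[B_0]+V\cdot J\Big)\le\Big(-\frac{13}{60}+C\sin\theta+o(1)\Big)\fe+C\CN .
\end{equation}

\emph{Step 3: the conformal field.}
In the variables of Lemma \ref{lem:bowl}, $2tv_iY$ converges smoothly to
\[
Y_\infty=KY_c-\tan^2\theta\sin\theta\,\bt,\qquad Y_c=-r\bt .
\]
Also $2t\,Y\cdot\nabla\Phi=z\,Y_\infty\cdot e+o(1)$. The second term of $Y_\infty$ and its gradient are bounded by $C\sin\theta$. So, with $\CD[Y_c]$ computed in the variable $y$,
\begin{equation}\label{tip3}
2t\big((Y\cdot\nabla\Phi)\fe+\CD[Y]\big)\le KQ_c+\big(C\sin\theta+o(1)\big)\fe,\qquad Q_c=z(Y_c\cdot e)\fe+\CD[Y_c].
\end{equation}

We have $\partial_rY_c=-\bt-r\theta'\nu$. Let $E$ be the symmetric gradient of $Y_c$. Its tangential part is $-\cos\theta$ times the identity on the $j+1$ directions of the bowl, and zero on the $k-1$ flat directions. With $q=\tan\theta/r$, its other nonzero entries are
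\[
E_{\nu\nu}=r\theta'\sin\theta,\qquad2\,\bt\cdot E\nu=r(q-\theta')\cos\theta .
\]
Since $j\ge1$, formulas \eqref{defD} and \eqref{algebra} give
\[
Q_c\le-\cos\theta\,\CN-r\sin\theta\,(z\fe-\theta'T)+r(q-\theta')\cos\theta\,|P\bt||P\nu| .
\]
By Lemma \ref{lem:profile}, $0\le q-\theta'\le1-2\theta'$ and $r(q-\theta')\cos\theta\le\sin\theta$. As $|P\bt|^2\le2\fe$, the last term is at most
\[
\tfrac23\cos\theta\,|P\nu|^2+\tfrac38r^2(q-\theta')^2\cos\theta\,|P\bt|^2\le\tfrac23\cos\theta\,\CN+\tfrac34r\sin\theta\,(1-2\theta')\fe .
\]

We now apply Lemma \ref{lem:T}. If $\gamma>0$, then $z=1+o(1)$ and $T\le2\fe$, so
\[
z\fe-\theta'T-\tfrac34(1-2\theta')\fe\ge\big(\tfrac14(1-2\theta')-o(1)\big)\fe .
\]
If $\gamma=0$, then $z\ge3/4$ and $T\le\fe$, and the same expression is at least $\frac12\theta'\fe$. In both cases,
\begin{equation}\label{tip4}
Q_c\le-\tfrac13\cos\theta\,\CN-\big(D(\theta)-o(1)\big)\fe,\qquad D(\theta)=\tfrac14r\sin\theta\;\theta'(1-2\theta').
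\end{equation}
The function $D$ is continuous, and it is positive for $\theta>0$.

\emph{Step 4: the choice of $K$.}
In the tip region $|Z|\le CKv/L$, so $t|Z|^2=o(1)$. Combining \eqref{young}, \eqref{errors} and \eqref{tip2}--\eqref{tip4}, we find
\[
2t\,(Q+V\cdot J)\le\Big(-\frac{13}{60}+C\sin\theta-KD(\theta)+o(1)\Big)\fe+\Big(C-\frac{Kc_0}3\Big)\CN .
\]
Choose $K$ so large that $Kc_0\ge3C$ and that $C\sin\theta-KD(\theta)\le1/5$ whenever $\cos\theta\ge c_0$. Then the right side is nonpositive for small $t$. This completes the proof of Lemma \ref{lem:pointwise}.\qed

\subsection{Proof of Proposition \ref{prop:inner}}

Apply Proposition \ref{prop:weighted} with $w_1=\chi_1^2e^\Phi$. The field
\[
V_1=\dv\big(w_1\omega\,(\nu\otimes X-X\otimes\nu)\big)
\]
is smooth and divergence free. Hence $\int V_1\cdot J\,d\mu_t=0$, and we may add this term to the right side. The integrand is then $w_1(Q+V\cdot J)\le0$, plus terms that contain a derivative of $\chi_1$.

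These terms are supported in $\{z\in I_1\}$. To bound them, use
\[
|\partial_t\chi_1|+|\nabla\chi_1|^2\le\frac Ct,\quad|B|+|Z|\le Cv,\quad\varrho^2\le Cv^2\zeta,\quad|X|\le\frac{Cv}L,\quad\omega\le CL\zeta\le CL\fe .
\]
Each term is then at most $Cv^2e^\Phi\fe$. Since $v^2=L/t$, this proves \eqref{almostmonotone} for $i=1$.\qed

\section{Gluing the inner and outer estimates}

\begin{Lemma}\label{lem:compare}
For small $t$ we have $\fe_0=\fe_1=1$ on $\{\frac34\le z\le\frac9{10}\}$. On $\{\frac{11}{10}\le z\le4\}$ we have $\fe_1\le CL\fe_2$ and $\fe_2\le CL\fe_1$.
\end{Lemma}

\begin{proof}
On the first set $s\le\frac9{10}+o(1)$, so $\xi_1=0$.

For the second set, let $b=\min\{1,|d|/\sqrt t\}$. By \eqref{shell1}, $|\nabla U|\asymp\sqrt t$ wherever $\frac{21}{20}\le z\le5$ and $|s-1|\le\frac1{50}$. Moving a distance $O(\sqrt t)$ changes $z$ by $o(1)$. Following gradient lines of $U$, and normal segments from $\Gamma_t$, we therefore get $\min\{1,|s-1|\}\asymp b$. By \eqref{HK}, the directions of $\xi_1$ and $\xi_2$ differ by at most $Cb$ when $b$ is small. Hence, for $i=1,2$,
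\[
cb^2\le1-|\xi_i|^2\le CLb^2,\qquad|\xi_1-\xi_2|^2\le CLb^2 .
\]
The claim now follows from the identity $2\fe_i=|J-\xi_i|^2+(1-|J|^2)+(1-|\xi_i|^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:restart}]
Let $\bar\CE=\CE_0+\CE_1+\CE_2$.

\emph{Step 1: an integrable growth rate.}
On each transition interval, another cutoff equals one and has a larger weight:
\[
\begin{aligned}
&\varphi_0-\varphi_1\ge\tfrac1{60}\ \text{ on }[\tfrac34,\tfrac45],&\qquad&\varphi_1-\varphi_0\ge\tfrac1{84}\ \text{ on }[\tfrac67,\tfrac9{10}],\\
&\varphi_1-\varphi_2\ge\tfrac2{15}\ \text{ on }[\tfrac{11}{10},\tfrac65],&&\varphi_2-\varphi_1\ge\tfrac16\ \text{ on }[3,4].
\end{aligned}
\]
By Lemma \ref{lem:compare}, $\mathcal R_i\le CL^2t^{-1+1/84}\,\bar\CE$ for $i=0,1,2$. Propositions \ref{prop:outer} and \ref{prop:inner} give
\begin{equation}\label{gronwall}
\bar\CE(t_2)\le\bar\CE(t_1)+C\int_{t_1}^{t_2}|\log t|^2\,t^{-1+1/84}\,\bar\CE(t)\,dt .
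\end{equation}

\emph{Step 2: the initial value.}
We have $\varphi_1\le-\frac1{15}$ for $z\le\frac65$, and $\varphi_1\le\varphi_2+\frac2{15}$ for $z\ge\frac65$. By Lemmas \ref{lem:mass} and \ref{lem:compare},
\[
\CE_1(t)\le CL^{\frac{m-1}2}t^{1/15}+CL\,t^{-2/15}\CE_2(t).
\]
Since $\CE_0+\CE_2\le Ct^{1/6}$ and $\frac16>\frac2{15}$, it follows that $\bar\CE(t)\to0$ as $t\to0$.

The coefficient in \eqref{gronwall} is integrable at $0$, so $\bar\CE(t)=0$ for all small $t>0$. The sets $\{\chi_i=1\}$ cover $\Omega$. So at $\mu_t$-almost every point some $\fe_i$ vanishes. At such a point $|J|=1$ and $|\xi_i|=1$, and the latter means that $x\in\Gamma_t$. This proves (R1).

\emph{Step 3: proof of {\rm(R2)}.}
By Proposition \ref{prop:U}, there is $r_1>0$ such that $x\cdot\nabla U=2U+S>0$ on $\{U>0\}\cap B_{r_1}$, around each singular point. For small $t>0$, no component of $\Gamma_t$ can lie inside such a ball. Indeed, at its point farthest from the center, the mean curvature vector $H\nu$ would satisfy $x\cdot H\nu<0$.

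So every component of $\Gamma_t$ meets the region where the flow is uniformly smooth up to $t=0$. Every component of $\Omega\setminus\Gamma_t$ therefore contains a ball of fixed radius. This proves (R2), and completes the proofs of Proposition \ref{prop:restart} and Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{}

\subsection{The profile of the bowl}

Let $\tan\theta=f'(r)$ and $q=\tan\theta/r$. The translator equation reads $\theta'=1-jq$.

\begin{Lemma}\label{lem:profile}
For $r>0$ we have
\[
\frac{\sin\theta\cos\theta}r<\theta'<q,\qquad q-\theta'\le1-2\theta' .
\]
The formula $g(\cos\theta)=r/\sin\theta$ defines a smooth function on $(0,1]$. It satisfies $g\ge1$ and $|a\,g'(a)|\le Cg(a)$.
\end{Lemma}

\begin{proof}
The function $q$ solves
\[
rq'=(1+r^2q^2)(1-jq)-q .
\]
Near $r=0$ we have $q=q_0+q_0^3r^2/(j+3)+O(r^4)$, where $q_0=1/(j+1)$. So $q'>0$ for small $r>0$. At a first positive zero of $q'$ we would have $1-jq>0$ and $rq''=2rq^2(1-jq)>0$, which is impossible. Thus $q'>0$ for all $r>0$.

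The equation now gives $\theta'=1-jq>q\cos^2\theta=\sin\theta\cos\theta/r$. From $q>q_0$ we get $\theta'<q$. Also $1-2\theta'=jq-\theta'\ge q-\theta'$.

It follows that $\theta$ is a diffeomorphism of $[0,\infty)$ onto $[0,\pi/2)$, and it extends to a smooth odd function of $r$. So $r/\sin\theta=1/(q\cos\theta)\ge j$ is a smooth even function of $\theta$, and hence a smooth function of $\cos\theta$. The bound on $g'$ follows from $0<d\log r/d\theta<1/(\sin\theta\cos\theta)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:defect}}

For \eqref{matrix}, the minimal connecting orbits include $\mathbf I-2s(z)\,\mathbf n\otimes\mathbf n$, where $|\mathbf n|=1$ and $s(z)=(1+e^{-\sqrt2z})^{-1}$; see \cite[Section 3.2]{FLWZ}. By \cite{DHS}, we can choose a mean convex $\Gamma_0$ that satisfies (G) and is close to a thin torus of revolution.

Let $\mathcal U\Subset\Omega_0^-$ be a thin tube around a loop that links the core circle once. Choose a smooth line field $\mathbf n\otimes\mathbf n$ on the complement of the core circle, constant outside a neighborhood of a spanning disc, which turns by $\pi$ along this loop. Let
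\[
\mathbf A^\ve(\cdot,0)=\mathbf I-2\chi\,s(-d/\ve)\,\mathbf n\otimes\mathbf n,
\]
where $\chi$ vanishes near the core circle and equals $1$ near $\overline{\Omega_0^-}$. These data are well prepared, with energy $\sigma\CH^2(\Gamma_0)+O(\ve)$. On $\mathcal U$ they converge to a smooth map into $O^-(2)\cong S^1$, of degree $\pm1$ along the loop.

The sets $\Omega_t^-$ increase, and they equal $\Omega$ for $t\ge t_1$, for some $t_1$. Let $\mathcal B\Subset\Omega$ be a cube containing $\mathcal U$. Let $\mathcal K$ be the closure of the simply connected set
\[
\big(\mathcal U\times(0,t_1+1)\big)\cup\big(\mathcal B\times(t_1,t_1+1)\big).
\]
Suppose that $\int_{\mathcal K}|\nabla_{x,t}\mathbf A^\ve|^2$ is bounded along a sequence. By Theorem \ref{thm:main}, a weak limit is an $H^1$ map into $O^-(2)$. On a simply connected set, such a map has a real-valued lifting with square integrable gradient \cite{BZ}.

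The trace of this lifting on $\mathcal U\times\{0\}$ is an $H^{1/2}$ lifting of the initial map. Locally it differs from a smooth lifting by a function in $H^{1/2}$ with values in $2\pi\mathbb Z$, and such a function is constant. So the initial map has a smooth lifting on $\mathcal U$. This contradicts its nonzero degree.\qed

\end{document}
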